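\documentclass{amsart}

\usepackage[bookmarks,colorlinks,breaklinks]{hyperref}
\hypersetup{linkcolor=blue,citecolor=blue,filecolor=blue,urlcolor=blue}
\usepackage{amsmath, amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\Fq{\mathbb{F}_q}
\def\bP{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\alg{\operatorname{alg}}
\def\Res{\operatorname{Res}}

\begin{document}

\title[The Guth-Katz bound over function fields]{The Guth-Katz bound on intersecting lines\\ over function fields of positive characteristic}
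\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{52C10, 14G17, 14N20, 12J10}


\begin{abstract}
By a theorem of Guth and Katz, $m$ lines in $\mathbb R^3$, at most $\sqrt m$ of which lie on any plane or quadric, have $O(m^{3/2})$ points of intersection.
In characteristic $p$ this is known when $m=O(p^2)$, and it is false in general.
It is proved here for all $m$ over every field that carries a valuation with finite residue field, and hence over $\Fq(t)$, over $\Fq((t))$, and over every finitely generated field.
The theorem of Guth and Zahl on curves of bounded degree is extended in the same way.
The method is to replace the flecnode polynomial by one built from a low degree equation that a surface satisfies over the $p^n$th powers in its function field, and then to bound the number of rational zeros of this polynomial on a curve independently of $n$.
As applications, Rudnev's point-plane bound and Bourgain's conjecture on unions of lines are obtained over these fields with no restriction on the size of the configuration.
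\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
One of the two incidence theorems behind the work of Guth and Katz~\cite{gk} on the Erd\H os distinct distances problem says that $m$ lines in $\mathbb R^3$ have $O(m^{3/2})$ points of intersection, unless many of them lie on a plane or a quadric.
The proof is algebraic.
The lines are placed on a surface of small degree, and the flecnode polynomial of Salmon and Cayley is used to show that a component of this surface containing too many lines is ruled.

In characteristic $p$ the theorem fails.
Let $r$ be a power of $p$ and consider the Hermitian surface
$$X_0^{r+1}+X_1^{r+1}+X_2^{r+1}+X_3^{r+1}=0.$$
It has $(r^2+1)(r^3+1)$ points over $\mathbb F_{r^2}$, and it contains $(r+1)(r^3+1)$ lines, of which $r+1$ pass through each of these points.
A plane or quadric contains at most $2(r+1)$ of the lines.
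If each line is kept with probability $1/r$, one is left with $m\asymp r^3$ lines having on the order of $m^{5/3}$ points of intersection.
What does survive in every field is the case of configurations that are small compared with the characteristic.

\begin{theorem}[Koll\'ar~\cite{kollar}, Guth-Zahl~\cite{gz}]
\label{known}
There are absolute constants $c,C>0$ with the following property.
Suppose $\cL$ is a set of $m$ lines in three-space over a field of characteristic $p$, where $p=0$ or $m\leq cp^2$.
If no plane or quadric contains more than $s$ of the lines, then at most $C(m^{3/2}+ms)$ points lie on two or more of them.
\end{theorem}

The hypothesis $m\leq cp^2$ is inherited by the consequences of Theorem~\ref{known}.
These include Rudnev's point-plane bound~\cite{rudnev}, on which much of the recent work on sums and products in positive characteristic rests; see also~\cite{pstx} for a recent use.
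Lewko's extension~\cite{lewko} of the Szemer\'edi-Trotter theorem to arbitrary fields has a similar limitation, in the form of an extra term $mn/p$.
So these results give no asymptotic information over a fixed infinite field such as $\mathbb F_2(t)$.

Such a field has no large finite subfields, and it is natural to expect its incidence geometry to resemble that of characteristic zero.
Bloom and Jones~\cite{bj} proved a sum-product theorem over function fields, and Bays and Martin~\cite{bm} obtained power-saving incidence bounds over valued fields with finite residue field; see also~\cite{tartarotti}.
But to our knowledge there is no infinite field of positive characteristic over which the conclusion of Theorem~\ref{known} has been established for all $m$.
The obstacle is that, once the degree of a surface exceeds $p$, its flecnode polynomial may vanish identically even though the surface is not ruled.
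The Hermitian surfaces are only the simplest examples of this behaviour, which is discussed in~\cite{eh,kollar}.

We show here that over valued fields with finite residue field the restriction on $m$ can be removed, with no loss in the exponent.

\begin{maintheorem}
\label{A}
Suppose $K$ is a field of positive characteristic that carries a valuation with finite residue field $\Fq$.
Suppose $\cL$ is a set of $m$ lines in $\bP^3$ over $K$, and no plane or smooth quadric contains more than $s$ of them.
Then the number of points lying on at least two lines of $\cL$ is at most
$$Cm^{3/2}+\tfrac12 ms,$$
where $C$ depends only on $q$.
\end{maintheorem}

The value group is arbitrary.
The theorem therefore applies to $\Fq(t)$ and $\Fq((t))$, and also to every finitely generated field of characteristic $p$, as one sees by extending the lexicographic valuation on $\mathbb F_p(t_1,\dots,t_n)$ to a finite extension.
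The exponent $3/2$ is optimal whenever $K$ is infinite: if $A\subseteq K$ has $n$ elements, then the $3n^2$ axis-parallel lines through $A^3$ have $n^3$ affine points of intersection, and one can take $s=O(n)$.

We do not classify the surfaces on which the flecnode polynomial vanishes, and in fact that polynomial plays no part in the proof.
Let $M$ be the function field of a surface $S$ of degree $d$.
For a suitable power $Q$ of $p$, a dimension count shows that the coordinate functions satisfy an equation of bounded degree, smaller than $Q$, over the subfield $M^Q$.
We take $Q$ as large as possible and differentiate the $Q$th roots of the coefficients.
This produces a polynomial
$$\sum_{|\alpha|\leq\delta}A_\alpha(X)^QX^\alpha,\qquad \delta=O(1),\quad \deg A_\alpha=O(d),$$
which is nonzero on $S$ but vanishes wherever two lines of $S$ meet (Proposition~\ref{flecnode}).
Its degree can be of order $Qd$, which is too large for B\'ezout's theorem to be useful.
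However, the finiteness of the residue field implies that on a line where it does not vanish identically, only $O(d)$ of its zeros are rational (Proposition~\ref{roots}).
The remaining lines are dealt with by means of a resultant.

Several of the techniques involved are borrowed.
Linear dependence over $M^Q$ is the standard description of nonclassical behaviour for curves; see St\"ohr-Voloch~\cite{sv} and Garcia-Voloch~\cite{gv}.
To bound the degrees of the $A_\alpha$ independently of $Q$ we expand over a $p$-basis, as in Derksen~\cite[$\S5$]{derksen} and Bell-Ghioca-Moosa~\cite[$\S5$]{bgm}, using an explicit formula of the kind found in~\cite{bccd,abc}.
The counting of rational roots along a tree of balls is adapted from Poonen~\cite{poonen}.
The passage from a single surface to an arbitrary configuration follows Koll\'ar~\cite{kollar}.

We give two applications.
The first is Rudnev's theorem~\cite{rudnev} without the hypothesis that the number of points is $O(p^2)$.

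\begin{corollary}
\label{pointplane}
Suppose $K$ is as in Theorem~\ref{A}.
Given $n$ points and $m\geq n$ planes in $\bP^3$ over $K$, with at most $s$ of the points on any line, the number of incidences between the points and the planes is at most $Cm\sqrt n+sm$, where $C$ depends only on $q$.
\end{corollary}

The second is a conjecture of Bourgain, proved over $\mathbb R$ by Guth and Katz~\cite{gk-joints}.
In positive characteristic Ellenberg and Hablicsek~\cite{eh} proved it under the further assumption that the lines do not concentrate on what they call flexy surfaces.
Over our fields that assumption is unnecessary.

\begin{corollary}
\label{bourgain}
Suppose $K$ is as in Theorem~\ref{A}, and $\cL$ is a set of $n^2$ lines in $\bP^3$ over $K$ with at most $n$ in any plane.
A set containing at least $n$ points of each line of $\cL$ has at least $cn^3$ elements, where $c>0$ depends only on $q$.
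\end{corollary}

The argument is not specific to lines.
Let us say that an irreducible surface $S\subseteq\bP^3$ is {\em doubly $e$-ruled} if the points lying on two distinct irreducible curves in $S$ of degree at most $e$ are Zariski dense in $S$.
The doubly $1$-ruled surfaces are the planes and the smooth quadrics (Fact~\ref{doubly}).
We obtain the following version of the theorem of Guth and Zahl~\cite{gz}, again with no restriction on $m$.

\begin{maintheorem}
\label{B}
Suppose $K$ is as in Theorem~\ref{A} and $e\geq1$.
There is a constant $C$, depending only on $q$ and $e$, such that every doubly $e$-ruled surface has degree at most $C$ and the following holds.
Suppose $\cC$ is a set of $m$ geometrically irreducible curves in $\bP^3$ over $K$, each of degree at most $e$, and no doubly $e$-ruled surface contains more than $s$ of them.
Then at most $C(m^{3/2}+ms)$ points of $\bP^3(K^{\alg})$ lie on two or more curves of $\cC$.
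\end{maintheorem}

Both theorems and both corollaries are deduced in Section~\ref{sect-incidence} from a structural statement, Theorem~\ref{partition}.

Finally, we mention two things that are not proved here.
We do not address the other incidence theorem of~\cite{gk}, which gives a finer bound for the points lying on many lines.
And we do not know whether Theorem~\ref{A} holds for every field in which the algebraic closure of $\mathbb F_p$ is finite, since the valuation is essential to our argument.

\subsection*{Conventions}
Throughout, $K$ is a field of characteristic $p>0$ with a valuation $v$ whose residue field is $\Fq$.
We write $k:=K^{\alg}$ and fix an extension of $v$ to $k$.
If $K$ is finite then $K=\Fq$, there are boundedly many curves over $K$ of each degree, and our results are trivial.
So we assume that $K$ is infinite.

Varieties are identified with their $k$-points.
Curves are irreducible over $k$, and surfaces are not assumed to be defined over $K$.
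The {\em conjugates} of an element or of a point are its images under $\operatorname{Aut}(k/K)$.
We view $k^3$ as the complement in $\bP^3$ of the plane $X_0=0$, and we use the same name for an affine variety and its projective closure.
Implied constants depend only on $q$ and $e$.

\bigskip
\section{Rational roots of lacunary polynomials}
\label{sect-roots}

\noindent
The following proposition is the only place where the valuation is used.
Note that the bound does not involve $Q$.
The polynomial $u^Q-u$ shows that no such bound holds over $\mathbb F_p^{\alg}$.

\begin{proposition}
\label{roots}
Suppose $Q$ is a power of $p$ and $1\leq b<Q$.
Suppose
$$P(u)=\sum_{i=0}^bu^iA_i(u)^Q$$
is nonzero, where each $A_i\in k[u]$ has degree at most $n$.
Then, for every $r\geq1$, the number of distinct roots of $P$ having at most $r$ conjugates is at most $b(q_rn+1)$, where $q_r:=q+q^2+\cdots+q^{r^3}$.
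\end{proposition}

\begin{proof}
By a {\em ball} we mean a set of the form $B=\{z\in k:v(z-a)\geq v(\rho)\}$ with $a,\rho\in k$.
We allow $\rho=0$, in which case $B=\{a\}$.
Let $\mu(B)$ be the number of roots of $P$ in $B$, counted with multiplicity.

For $\rho\neq0$, every exponent occurring in the polynomial $P(a+\rho u)$ is congruent modulo $Q$ to one of $0,\dots,b$.
Moreover $\mu(B)$ is one of these exponents: it is the degree of the reduction of $P(a+\rho u)$, once that polynomial has been scaled so that the least valuation of a coefficient is $0$.
Similarly $\mu(\{a\})$ is the least exponent occurring in $P(a+u)$.
So for every ball we can write
$$\mu(B)=Q\kappa(B)+\iota(B)\qquad\text{with }\kappa(B)\geq0\text{ and }0\leq\iota(B)\leq b.$$
Set $w(B):=bq_r\kappa(B)+\iota(B)$.
As $\deg P\leq Qn+b<Q(n+1)$, we always have $\kappa(B)\leq n$, and hence $w(B)\leq b(q_rn+1)$.

It therefore suffices to show that if $Z$ is a nonempty set of roots of $P$, each with at most $r$ conjugates, and $B$ is the smallest ball containing $Z$, then $|Z|\leq w(B)$.
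We argue by induction on $|Z|$.
If $|Z|=1$ then $\mu(B)\geq1$, and so $w(B)\geq1$.

Suppose $|Z|>1$.
Choose $a,a'\in Z$ with $v(a'-a)$ least, and let $\rho:=a'-a$.
Then $B=\{z:v(z-a)\geq v(\rho)\}$.
For $z\in Z$ the element $(z-a)/\rho$ has at most $r^3$ conjugates, so some $p$-power of it has degree at most $r^3$ over $K$.
Since finite fields are perfect, the residue of $(z-a)/\rho$ has degree at most $r^3$ over $\Fq$.
There are at most $q_r$ such residues.
Sorting by residue, we partition $Z$ into nonempty sets $Z_1,\dots,Z_t$ with $2\leq t\leq q_r$.
The smallest balls $B_1,\dots,B_t$ containing them are pairwise disjoint subsets of $B$, so that
$$Q\sum_j\kappa(B_j)+\sum_j\iota(B_j)\ \leq\ Q\kappa(B)+\iota(B).$$
As $\iota(B)<Q$, this gives $\sum_j\kappa(B_j)\leq\kappa(B)$.
If equality holds then $\sum_j\iota(B_j)\leq\iota(B)$, and so $\sum_jw(B_j)\leq w(B)$.
If not, then
$$\sum_jw(B_j)\ \leq\ bq_r\big(\kappa(B)-1\big)+tb\ \leq\ w(B).$$
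In either case the induction hypothesis yields $|Z|\leq\sum_jw(B_j)\leq w(B)$.
\end{proof}

\bigskip
\section{Frobenius forms along curves}
\label{sect-forms}

\noindent
In this section we transfer Proposition~\ref{roots} to space curves.
It is convenient to keep the variables that are raised to the $Q$th power apart from those that are not, so let $X=(X_1,X_2,X_3)$ and $T=(T_1,T_2,T_3)$ be two triples of indeterminates.

\begin{definition}[$Q$-forms]
\label{defform}
Suppose $Q$ is a power of $p$.
A {\em $Q$-form of type $(b,n)$} is a polynomial
$$\Theta(X,T)=\sum_{|\alpha|\leq b}A_\alpha(X)^QT^\alpha$$
where each $A_\alpha\in k[X]$ has degree at most $n$.
The $A_\alpha^Q$ are its {\em coefficients}, and its {\em diagonal} is $\Theta^\Delta(X):=\Theta(X,X)$.
\end{definition}

Since $k$ is perfect, the $Q$-forms of a given type make up a $k$-vector space.
Types add under multiplication.

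A $Q$th power is constant to order $Q$ at every point.
This allows us to freeze the coefficients of a form.

\begin{lemma}
\label{freeze}
Suppose $\gamma\subseteq k^3$ is a curve of degree at most $e$, and $\Theta$ is a $Q$-form of type $(b,n)$ with $Q>be$.
If $\Theta^\Delta$ vanishes on $\gamma$ then $\Theta$ vanishes on $\gamma\times\gamma$.
\end{lemma}

\begin{proof}
Let $a$ be a smooth point of $\gamma$.
The function
$$\Theta(X,X)-\Theta(a,X)=\sum_\alpha\big(A_\alpha(X)-A_\alpha(a)\big)^QX^\alpha$$
on $\gamma$ vanishes at $a$ to order at least $Q$, and hence so does $\Theta(a,X)$.
The latter is a polynomial of degree at most $b$, so by B\'ezout's theorem it vanishes on $\gamma$.
As the smooth points are dense in $\gamma$, the lemma follows.
\end{proof}

\begin{definition}[Well placed curves]
\label{defplaced}
A curve $\gamma\subseteq k^3$ is {\em well placed} if its projective closure misses the line $X_0=X_1=0$, and $k(\gamma)$ is separable over $k(u)$, where $u$ is the restriction of $X_1$ to $\gamma$.
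\end{definition}

If $\gamma$ is well placed then $u:\gamma\to\mathbb A^1$ is a finite morphism whose degree is that of $\gamma$, and $X_2/u$ and $X_3/u$ are regular at the points of $\gamma$ at infinity.

\begin{proposition}
\label{zeros}
Suppose $\gamma$ is a well placed curve of degree at most $e$, and $\Theta$ is a $Q$-form of type $(b,n)$, with $b\geq 1$, such that $\Theta^\Delta$ does not vanish identically on $\gamma$.
Then the number of zeros of $\Theta^\Delta$ on $\gamma$ that have at most $e^2$ conjugates is at most $C(n+1)$, where $C$ depends only on $q$, $e$, and $b$.
\end{proposition}

\begin{proof}
If $Q\leq be^2$ then $\deg\Theta^\Delta\leq be^2n+b$ and B\'ezout's theorem suffices.
So assume that $Q>be^2$.

Let $f:=\deg\gamma$, and let $\Gamma$ be the normalisation of the affine $u$-line in the Galois closure of $k(\gamma)/k(u)$.
The embeddings of $k(\gamma)$ into $k(\Gamma)$ over $k(u)$ correspond to finite separable morphisms $y_1,\dots,y_f:\Gamma\to\gamma$.
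Consider the regular function
$$P:=\prod_{i,j=1}^f\Theta(y_i,y_j)$$
on $\Gamma$.
(When $\gamma$ is a line this is just the restriction of $\Theta^\Delta$.)

We first check that $P$ has the shape required by Proposition~\ref{roots}.
The polynomial $\prod_{i,j}\Theta(X^{(i)},T^{(j)})$ is symmetric in the triples $X^{(1)},\dots,X^{(f)}$, and separately in the triples $T^{(1)},\dots,T^{(f)}$.
It is therefore a sum of products $A^QB$, where $A$ is a symmetric polynomial in the $X^{(i)}$ of degree at most $ne^2$ and $B$ is a symmetric polynomial in the $T^{(j)}$ of degree at most $be^2$.
Now, the value at $(y_1,\dots,y_f)$ of a symmetric polynomial of degree $t$ is Galois invariant and integral over $k[u]$, and its quotient by $u^t$ is regular at infinity.
So that value is a polynomial in $u$ of degree at most $t$.
Hence
$$P=\sum_{i=0}^{be^2}u^iA_i(u)^Q\qquad\text{with }A_i\in k[u]\text{ and }\deg A_i\leq ne^2.$$

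Next we check that $P\neq0$.
Suppose that $\Theta(y_i,y_j)=0$ for some $i$ and $j$.
For all but finitely many $z\in\Gamma$, the point $y_j(z)$ is smooth on $\gamma$ and $y_j$ is unramified at $z$.
As in the proof of Lemma~\ref{freeze}, the function $\Theta(y_i(z),y_j)$ vanishes at $z$ to order at least $Q$.
So the restriction to $\gamma$ of the polynomial $\Theta(y_i(z),T)$ vanishes at $y_j(z)$ to order at least $Q>be$, and is therefore zero.
Evaluating at $y_i(z)$ gives $\Theta^\Delta(y_i(z))=0$.
Thus $\Theta^\Delta$ has infinitely many zeros on $\gamma$, contrary to assumption.

Finally, suppose $a\in\gamma$ is a zero of $\Theta^\Delta$ with at most $e^2$ conjugates.
Evaluating $P$ at a point of $y_1^{-1}(a)$ shows that $u(a)$ is a root of $P$, and it too has at most $e^2$ conjugates.
Each fibre of $u$ has at most $e$ points, so the result follows from Proposition~\ref{roots}.
\end{proof}

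\bigskip
\section{A substitute for the flecnode polynomial}
\label{sect-flecnode}

\noindent
The results of this section are geometric, and hold over any algebraically closed field of characteristic $p$.
Fix $e\geq1$.
Let $Q_0$ be the least power of $p$ with $Q_0\geq6e^3$, and set
$$\delta:=\lceil Q_0/e\rceil-1,\qquad N:=\binom{\delta+3}{3}.$$
So $N$ is the number of monomials of degree at most $\delta$ in three variables, and
\begin{equation}
\label{constants}
\delta e<Q_0\qquad\text{and}\qquad N>\frac{(\delta+1)^3}{6}\geq\frac{Q_0^3}{6e^3}\geq Q_0^2.
\end{equation}

Fix also an irreducible polynomial $F\in k[X]$ of degree $d$, with partial derivatives $F_1,F_2,F_3$, and assume that $F_3\neq0$.
Let $S\subseteq k^3$ be the surface it defines, let $M:=k(S)$, and let $x=(x_1,x_2,x_3)\in M^3$ be the triple of coordinate functions.
Then $x_1,x_2$ is a separating transcendence basis for $M$ over $k$.
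Hence, for each power $Q$ of $p$, the monomials $x_1^ix_2^j$ with $0\leq i,j<Q$ form a basis for $M$ over $M^Q$.

\medskip
\subsection{Relations over $M^Q$}
We begin by expanding polynomials in this basis, with control on the degrees.
Formulas of this kind are used in effective proofs of Christol's theorem~\cite{bccd,abc}.

\begin{lemma}
\label{split}
For every $g\in k[X]$ there are polynomials $B_{ij}\in k[X]$, of degree at most $d-1+\frac{\deg g}{Q}$, such that
$$F_3(x)^Qg(x)=\sum_{0\leq i,j<Q}x_1^ix_2^jB_{ij}(x)^Q.$$
\end{lemma}

\begin{proof}
Sorting monomials by their exponents modulo $Q$, write
$$gF_3F^{Q-1}=\sum_{0\leq i,j,l<Q}X_1^iX_2^jX_3^l\,B_{ijl}^Q,$$
and let $B_{ij}:=B_{i,j,Q-1}$.
The left-hand side has degree at most $\deg g+Qd-1$.
So $Q\deg B_{ij}+Q-1\leq\deg g+Qd-1$, which is the stated bound.

Now substitute $(x_1,x_2,x_3+\tau)$ for $X$ and work in $M[\tau]/(\tau^Q)$.
Since
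$$F(x_1,x_2,x_3+\tau)\equiv F_3(x)\tau\pmod{\tau^2},$$
the left-hand side becomes $g(x)F_3(x)^Q\tau^{Q-1}$.
The right-hand side becomes
$$\sum_{i,j,l}x_1^ix_2^j(x_3+\tau)^lB_{ijl}(x)^Q.$$
Comparing the coefficients of $\tau^{Q-1}$ gives the identity.
\end{proof}

For $Q\geq Q_0$ a power of $p$, and $b\leq\delta$, consider the $M$-vector space of {\em relations}
$$\cR(Q,b):=\Big\{(c_\alpha)_{|\alpha|\leq b}\ :\ c_\alpha\in M\text{ and }\sum_\alpha c_\alpha^Qx^\alpha=0\Big\}.$$

\begin{lemma}
\label{basis}
The space $\cR(Q,b)$ has a basis of vectors whose entries are polynomials in $x$ of degree at most $Nd$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{split} to each $X^\alpha$ with $|\alpha|\leq b$.
As $b<Q$, we obtain polynomials $B_{ij}^{(\alpha)}$ of degree less than $d$ such that, for all $c_\alpha\in M$,
$$F_3(x)^Q\sum_\alpha c_\alpha^Qx^\alpha=\sum_{i,j}x_1^ix_2^j\Big(\sum_\alpha B_{ij}^{(\alpha)}(x)\,c_\alpha\Big)^Q.$$
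So $\cR(Q,b)$ is the kernel of a matrix with at most $N$ columns whose entries are the $B_{ij}^{(\alpha)}(x)$.
By Cramer's rule this kernel has a basis whose nonzero entries are, up to sign, minors of that matrix.
\end{proof}

\begin{lemma}
\label{largest}
If $d>\delta$ then there is a largest power $Q\geq Q_0$ of $p$ such that $\cR(Q,\delta)\neq0$.
\end{lemma}

\begin{proof}
Since $[M:M^{Q_0}]=Q_0^2<N$, we have $\cR(Q_0,\delta)\neq0$.

Let $W_Q\subseteq M^N$ be the $M$-span of the vectors $(c_\alpha^Q)$ with $c\in\cR(Q,\delta)$.
Then $W_{pQ}\subseteq W_Q$, so these spaces are equal to a fixed $W$ for all large $Q$.
We need to show that $W=0$.
As $W_Q$ is spanned by vectors over $M^Q$, the reduced echelon basis of $W$ has its entries in $\bigcap_QM^Q=k$.
Every $w\in W$ satisfies $\sum_\alpha w_\alpha x^\alpha=0$.
So if $W\neq0$ then some nonzero polynomial in $k[X]$ of degree at most $\delta$ vanishes on $S$, which is impossible as $d>\delta$.
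\end{proof}

\medskip
\subsection{Differentiating a relation}
We can now construct the polynomial that detects points of intersection.

\begin{proposition}
\label{flecnode}
Suppose $d>\delta$.
There exist a power $Q\geq Q_0$ of $p$ and a $Q$-form $\Phi$ of type $\big(\delta,(N+1)d\big)$ such that
\begin{itemize}
\item[(i)] $\Phi^\Delta$ does not vanish identically on $S$, and
\item[(ii)] $\Phi^\Delta(a)=0$ whenever $a$ lies on two distinct curves in $S$ of degree at most $e$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $Q$ be given by Lemma~\ref{largest}, and write $\cR:=\cR(Q,\delta)$.
For $j=1,2$ consider the derivation
$$\partial_j:=F_3\frac{\partial}{\partial X_j}-F_j\frac{\partial}{\partial X_3}$$
of $k[X]$.
It kills $F$, and the derivation it induces on $M$ is $F_3(x)\,\partial/\partial x_j$.
In particular the common kernel of $\partial_1$ and $\partial_2$ on $M$ is $M^p$.

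We claim that $\cR$ is not preserved by both $\partial_1$ and $\partial_2$, acting entrywise.
Suppose it is, and take a nonzero $c\in\cR$ of minimal support, scaled so that one of its entries is $1$.
Then $\partial_1c$ and $\partial_2c$ lie in $\cR$ and have smaller support, so they are zero.
Hence the entries of $c$ are $p$th powers, and their $p$th roots form a nonzero element of $\cR(pQ,\delta)$.
This contradicts the choice of $Q$.

By the Leibniz rule, it follows that $\partial_jc\notin\cR$ for some $j$ and some member $c$ of the basis given by Lemma~\ref{basis}.
Write $c_\alpha=C_\alpha(x)$ with $C_\alpha\in k[X]$ of degree at most $Nd$, and set
$$\Phi(X,T):=\sum_\alpha(\partial_jC_\alpha)(X)^QT^\alpha.$$
This has the required type, and~(i) is the statement that $\partial_jc\notin\cR$.

For~(ii), suppose $a\in\gamma\cap\gamma'$, where $\gamma\neq\gamma'$ are curves in $S$ of degree at most $e$.
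The diagonal of the form $\sum_\alpha C_\alpha(X)^QT^\alpha$ vanishes on $S$, and $Q>\delta e$ by~(\ref{constants}).
So by Lemma~\ref{freeze} this form vanishes on $\gamma\times\gamma$ and on $\gamma'\times\gamma'$.
Setting $T=a$ and taking a $Q$th root, we find that the polynomial
$$H(X):=\sum_\alpha(a^\alpha)^{1/Q}\,C_\alpha(X)$$
vanishes on $\gamma\cup\gamma'$.
If $a$ is a smooth point of $S$ then the differential of $H|_S$ at $a$ is zero, as otherwise the zero set of $H$ in $S$ would be a smooth curve near $a$ and could not contain both $\gamma$ and $\gamma'$.
Since $\partial_j$ is tangent to $S$, we get $(\partial_jH)(a)=0$.
If $a$ is a singular point of $S$ then the vector field $\partial_j$ vanishes at $a$, and again $(\partial_jH)(a)=0$.
Thus $\Phi^\Delta(a)=(\partial_jH)(a)^Q=0$.
\end{proof}

\begin{remark}
\label{bounded}
Every irreducible surface has an equation with $F_3\neq0$ in suitable coordinates.
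So Proposition~\ref{flecnode} shows that doubly $e$-ruled surfaces have degree at most $\delta$.
\end{remark}

The polynomial $\Phi^\Delta$ might vanish identically on as many as $Qd^2$ lines of $S$, up to a constant factor, and this is too many to discard.
The following supplement will take care of them.

\begin{lemma}
\label{resultant}
Suppose $Q$ and $\Phi$ are as in Proposition~\ref{flecnode}.
There is a $Q$-form $\Psi$ of type $\big(2\delta^2,2\delta(N+1)d\big)$, not involving $T_3$, such that
\begin{itemize}
\item[(i)] some coefficient of $\Psi$ does not vanish identically on $S$, and
\item[(ii)] $\Psi$ vanishes on $\gamma\times\gamma$ whenever $\gamma\subseteq S$ is a curve of degree at most $e$ on which $\Phi^\Delta$ vanishes.
\end{itemize}
\end{lemma}

\begin{proof}
The proof of Proposition~\ref{flecnode} chose $Q$ with $\cR(Q,\delta)\neq 0$.
Let $b\leq\delta$ be least such that $\cR(Q,b)\neq0$.
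By Lemma~\ref{basis} there is a $Q$-form $\Lambda$ of type $(b,Nd)$ with $\Lambda(x,T)\neq0$ and $\Lambda(x,x)=0$.
By the minimality of $b$, the polynomial $\Lambda(x,T)$ is irreducible in $M^Q[T]$.
It involves $T_3$, because the $x_1^ix_2^j$ with $i,j<Q$ are linearly independent over $M^Q$.
And it does not divide $\Phi(x,T)$, because $\Phi(x,x)\neq0$.

Delete from $\Lambda$ and $\Phi$ the terms whose coefficients vanish on $S$.
This does not change their values on $S\times k^3$, and it ensures that substituting $x$ for $X$ preserves their degrees in $T_3$.
Let
$$\Psi:=\Res_{T_3}(\Lambda,\Phi).$$
This is a determinant of size at most $2\delta$ whose entries are $Q$-forms of type $\big(\delta,(N+1)d\big)$, so it has the stated type.
By Gauss's lemma $\Lambda(x,T)$ and $\Phi(x,T)$ are coprime in $M^Q(T_1,T_2)[T_3]$.
Hence $\Psi(x,T)\neq0$, which is~(i).
If $\gamma$ is as in~(ii) then both $\Lambda$ and $\Phi$ vanish on $\gamma\times\gamma$, by Lemma~\ref{freeze}.
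So does $\Psi$, since it lies in the ideal they generate.
\end{proof}

\bigskip
\section{Intersections of curves on a single surface}
\label{sect-surface}

\noindent
Given a finite set $\cC$ of curves in $\bP^3$, let $r(a)$ be the number of them that pass through the point $a$.
We count the points of intersection with multiplicity, setting
$$I(\cC):=\sum_{a\,:\,r(a)\geq1}\big(r(a)-1\big).$$
Our aim in this section is the following bound.

\begin{theorem}
\label{onesurface}
Suppose $S\subseteq\bP^3$ is an irreducible surface of degree $d$ that is not doubly $e$-ruled, and $\cC$ is a finite set of curves in $S$, each defined over $K$ and of degree at most $e$.
Then
$$I(\cC)=O\big(d\,|\cC|+d^3\big).$$
\end{theorem}

\begin{proof}
We first choose coordinates so that:
\begin{itemize}
\item[(a)] the plane at infinity contains neither $S$, nor a curve of $\cC$, nor a point lying on two curves of $\cC$;
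\item[(b)] the affine equation $F$ of $S$ has $F_3\neq0$;
\item[(c)] every curve of $\cC$ is well placed; and
\item[(d)] distinct curves of $\cC$ project to distinct curves in the $(X_1,X_2)$-plane.
\end{itemize}
Each of these holds for a general coordinate system.
For~(b), this is because the partial derivatives of an irreducible homogeneous polynomial over $k$ are not all zero.
For~(c), it is enough that the line $X_0=X_1=0$ miss each curve together with its tangent line at one chosen smooth point.
For~(d), given $\gamma\neq\gamma'$, it is enough that the centre of projection lie off the cone over $\gamma'$ whose vertex is a chosen point of $\gamma\setminus\gamma'$.
Since $K$ is infinite, $\operatorname{GL}_4(K)$ is Zariski dense in $\operatorname{GL}_4(k)$, and the change of coordinates can be made over $K$.

Two curves of $\cC$ have at most $e^2$ points in common, and these are permuted by $\operatorname{Aut}(k/K)$.
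So every point $a$ with $r(a)\geq2$ has at most $e^2$ conjugates.

\begin{claim}
\label{marking}
There exist a polynomial $G\in k[X]$ of degree $O(d)$ that does not vanish identically on $S$, and, for each $\gamma\in\cC$ on which $G$ does not vanish identically, a set $Z_\gamma\subseteq\gamma$ of size $O(d)$, with the following property.
If $r(a)\geq2$ and $G(a)\neq0$, then $a\in Z_\gamma$ for all but at most one of the curves $\gamma\in\cC$ through $a$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{marking}]
Let $Y$ be the set of affine points lying on two distinct curves in $S$ of degree at most $e$.
If we can find $G$ vanishing on $Y$, then we may take every $Z_\gamma$ to be empty.

Suppose first that $d\leq\delta$.
The curves of degree at most $e$ form a constructible family.
So, by quantifier elimination, $Y$ is a boolean combination of the zero sets of $O(1)$ polynomials of degree $O(1)$.
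Let $G$ be the product of those among them that do not vanish identically on $S$.
The dense open subset of $S$ where $G\neq0$ is either contained in $Y$ or disjoint from it.
Since $S$ is not doubly $e$-ruled, it is disjoint from $Y$, and so $G$ vanishes on $Y$.

Suppose now that $d>\delta$, and let $Q$, $\Phi$, and $\Psi$ be given by Proposition~\ref{flecnode} and Lemma~\ref{resultant}.
If $Q\leq2\delta^2e$ then $G:=\Phi^\Delta$ has degree $O(d)$ and vanishes on $Y$.
So we may assume that
\begin{equation}
\label{Qlarge}
Q>2\delta^2e.
\end{equation}
Let $G$ be the $Q$th root of a coefficient of $\Psi$ that does not vanish identically on $S$.
It has degree $O(d)$.
To each $\gamma\in\cC$ on which $G$ does not vanish identically we will attach a $Q$-form $\Theta_\gamma$, of type $\big(2\delta^2,2\delta(N+1)d\big)$, whose diagonal does not vanish identically on $\gamma$.

If $\Phi^\Delta$ does not vanish identically on $\gamma$, we say that $\gamma$ is of the {\em first kind} and we set $\Theta_\gamma:=\Phi$.

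Otherwise $\gamma$ is of the {\em second kind}.
In this case, choose coefficients $A_1^Q,\dots,A_t^Q$ of $\Psi$ whose restrictions to $\gamma$ form a basis for the $k$-span of the restrictions of all the coefficients.
By the choice of $G$ we have $t\geq1$.
There are nonzero polynomials $\psi_1,\dots,\psi_t\in k[T_1,T_2]$, of degree at most $2\delta^2$, such that
$$\Psi(a,T)=\sum_{l=1}^tA_l(a)^Q\psi_l(T)\qquad\text{for all }a\in\gamma.$$
Let $h\in k[T_1,T_2]$ be the irreducible equation of the projection of $\gamma$, let $h^j$ be the highest power of $h$ dividing all the $\psi_l$, and set
$$\Theta_\gamma(X,T):=\sum_{l=1}^tA_l(X)^Q\,\frac{\psi_l(T)}{h(T)^j}.$$
So we have
\begin{equation}
\label{factor}
\Psi(a,T)=h(T)^j\,\Theta_\gamma(a,T)\qquad\text{for all }a\in\gamma.
\end{equation}
If $\Theta_\gamma^\Delta$ vanished on $\gamma$ then, by~(\ref{Qlarge}) and Lemma~\ref{freeze}, $\Theta_\gamma$ would vanish on $\gamma\times\gamma$.
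As the $A_l^Q$ are linearly independent on $\gamma$, every $\psi_l/h^j$ would then vanish on $\gamma$ and be divisible by $h$.
This contradicts the choice of $j$.

For curves of either kind, let $Z_\gamma$ be the set of zeros of $\Theta_\gamma^\Delta$ on $\gamma$ that have at most $e^2$ conjugates.
By Proposition~\ref{zeros}, $|Z_\gamma|=O(d)$.

Now suppose that $r(a)\geq2$ and $G(a)\neq0$.
By Proposition~\ref{flecnode}(ii) we have $\Phi^\Delta(a)=0$, so $a\in Z_\gamma$ for every $\gamma$ of the first kind through $a$.
It remains to show that if two distinct curves $\gamma$ and $\gamma'$ of the second kind pass through $a$, then $a\in Z_\gamma$.
By Lemma~\ref{resultant}(ii), the polynomial $\Psi(a,T)$ vanishes on $\gamma'$.
By~(d), the polynomial $h$ attached to $\gamma$ does not vanish identically on $\gamma'$.
So~(\ref{factor}) shows that $\Theta_\gamma(a,T)$ vanishes on $\gamma'$, and in particular at $a$.
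That is, $\Theta_\gamma^\Delta(a)=0$, as required.
\end{proof}

Let $\cC_0$ be the set of curves of $\cC$ on which $G$ vanishes identically.
They lie in the intersection of $S$ with a surface of degree $O(d)$ that does not contain $S$.
So $I(\cC_0)=O(d^3)$, by Koll\'ar's genus bound (Fact~\ref{genus}).
Each of the other curves contains at most $e\deg G$ zeros of $G$.
Summing separately over the points where $G$ vanishes and those where it does not, we obtain
$$I(\cC)\ \leq\ I(\cC_0)+\sum_{\gamma\in\cC\setminus\cC_0}\big(e\deg G+|Z_\gamma|\big)\ =\ O\big(d^3+d\,|\cC|\big).$$
This completes the proof of Theorem~\ref{onesurface}.
\end{proof}

\bigskip
\section{Incidence bounds over valued fields with finite residue field}
\label{sect-incidence}

\noindent
We now consider arbitrary configurations.
Call a partition of a finite set of curves {\em admissible} if each class with more than one element lies on a doubly $e$-ruled surface.
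The {\em overlap} of a partition is
$$\sum_{a\,:\,c(a)\geq1}\big(c(a)-1\big),$$
where $c(a)$ is the number of classes that have a curve passing through $a$.

\begin{theorem}
\label{partition}
Suppose $\cC$ is a set of $m$ curves in $\bP^3$, each defined over $K$ and of degree at most $e$.
\begin{itemize}
\item[(i)] If the curves all lie on a possibly reducible surface of degree $D$, then $\cC$ has an admissible partition with overlap $O(mD+D^3)$.
\item[(ii)] In any case, $\cC$ has an admissible partition with overlap $O(m^{3/2})$.
\end{itemize}
\end{theorem}

\begin{proof}
For~(i), let $S_1,\dots,S_t$ be the irreducible components of the surface, of degrees $d_1,\dots,d_t$.
Let $\cC_i$ be the set of curves for which $S_i$ is the first component containing them.
If $S_i$ is doubly $e$-ruled and $\cC_i$ is nonempty, we make $\cC_i$ a single class.
The other $\cC_i$ we break into singletons.
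This partition is admissible.

Suppose curves from several of the $\cC_i$ pass through a point $a$, and let $i$ be the least index that occurs.
A curve through $a$ with a larger index meets $S_i$ at $a$ and is not contained in $S_i$.
But a given curve meets the components that do not contain it in at most $eD$ points altogether.
So the partition into the sets $\cC_i$ has overlap at most $meD$.
Breaking $\cC_i$ into singletons increases the overlap by $I(\cC_i)$.
By Theorem~\ref{onesurface} the total is therefore at most
$$meD+\sum_iO\big(d_i|\cC_i|+d_i^3\big)=O(mD+D^3).$$

For~(ii), let $D:=\lceil\sqrt{6em}\,\rceil$.
Vanishing on a curve of degree at most $e$ imposes at most $eD+1$ linear conditions on homogeneous polynomials of degree $D$, and
$$\binom{D+3}{3}>\frac{(D+1)D^2}{6}\geq m(eD+1).$$
So the curves lie on a surface of degree at most $D$, and~(i) applies.
\end{proof}

\medskip
\subsection{Proofs of Theorems~\ref{A} and~\ref{B}}
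The bound on the degree of doubly $e$-ruled surfaces is Remark~\ref{bounded}.
Suppose no such surface contains more than $s$ curves of $\cC$, and take the partition given by Theorem~\ref{partition}(ii).
A class with $m_j>1$ elements has $m_j\leq s$, and its curves meet one another in at most $e^2\binom{m_j}{2}\leq\frac12e^2m_js$ points.
Every other point of intersection contributes at least $1$ to the overlap.
So the number of points of intersection is at most
$$O(m^{3/2})+\tfrac12e^2ms.$$
This proves Theorem~\ref{B}.
By Fact~\ref{doubly}, the case $e=1$ is Theorem~\ref{A}.
\qed

\begin{remark}
The size of the residue field enters only through the number $q_r$ of Proposition~\ref{roots}, which for lines is $q_1=q$.
So the constant in Theorem~\ref{A} may be taken to be $C_pq$, with $C_p$ depending only on $p$.
Some growth in $q$ is unavoidable: when $q$ is a large square, the Hermitian example of the Introduction shows that the constant is at least a fixed multiple of $q^{1/4}$.
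\end{remark}

\medskip
\subsection{Points and planes}
We prove Corollary~\ref{pointplane}, using a version of de Zeeuw's~\cite{dezeeuw} translation of point-plane incidences into intersections of lines.

After a general projective transformation over $K$, we may assume that the points are affine, say $P=(a,b,c)$, with no two sharing a value of $a$ or of $b$.
We may also assume that the planes $\pi$ have equations $X_3=\lambda X_1+\mu X_2+\nu$, with no two sharing a value of $\lambda$ or of $\mu$.
Consider the lines
$$\ell_P:=\{(b,\,t,\,c-at):t\in k\},\qquad \ell_\pi:=\{(t,\,\lambda,\,\mu t+\nu):t\in k\}.$$
The $\ell_P$ are pairwise disjoint in $\bP^3$, and so are the $\ell_\pi$.
The lines $\ell_P$ and $\ell_\pi$ meet if and only if $c-a\lambda=\mu b+\nu$, that is, if and only if $P\in\pi$.
Distinct incidences give distinct points of intersection.

The $n$ lines $\ell_P$ lie on a surface of degree $D\leq\lceil\sqrt{6n}\,\rceil$.
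The $\ell_\pi$ that do not lie on this surface account for at most $mD$ incidences.
Apply Theorem~\ref{partition}(i) to all the lines of both families that do lie on it.
The number of incidences between lines in different classes is $O\big((m+n)D+D^3\big)=O(m\sqrt n)$.

It remains to consider a class, coming from $n_j$ points and $m_j$ planes say, within which there is at least one incidence.
If it lies on a plane then $n_j=m_j=1$.
If it lies on a smooth quadric, then its lines $\ell_P$ belong to one ruling and its lines $\ell_\pi$ to the other, so that each of the $n_j$ points is on each of the $m_j$ planes.
In that case either $m_j=1$, or the points are collinear and $n_j\leq s$.
So every class contributes at most $n_j+sm_j$ incidences, and together they contribute at most $n+sm$.
As $n\leq m$, this gives the corollary.
\qed

\medskip
\subsection{Unions of lines}
We prove Corollary~\ref{bourgain}.
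Let $C\geq1$ be the implied constant in Theorem~\ref{partition}(ii) for $e=1$.
We may assume that $n\geq4C$.
Take $m:=\lfloor n^2/(16C^2)\rfloor$ lines of $\cL$, and on each of them mark $n$ points of the given set.
Partition these lines as in Theorem~\ref{partition}(ii).

The lines in a class of size $m_j$ have at least $m_jn/2$ distinct marked points between them.
This is clear for a singleton.
For a class on a smooth quadric it holds because no point is on more than two of the lines.
For a class on a plane we have $m_j\leq n$, and there are at least $m_jn-\binom{m_j}{2}$ marked points.
Summing over the classes and subtracting the overlap, we find that the given set has at least
$$\frac{mn}{2}-Cm^{3/2}\ \geq\ \frac{mn}{4}\ \geq\ \frac{n^3}{128C^2}$$
elements.
\qed

\bigskip

\appendix

\section{Two facts about curves on surfaces}

\noindent
Both of the following are known; see~\cite{kollar}.
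We include proofs to make it clear that they require no assumption on the characteristic.

\begin{fact}[Koll\'ar]
\label{genus}
Suppose $S,S'\subseteq\bP^3$ are surfaces of degrees $d$ and $d'$ with no common component, and $\cC$ is a set of curves contained in $S\cap S'$.
Then $I(\cC)\leq\frac12dd'(d+d'-2)$.
\end{fact}

\begin{proof}
We may assume that $\cC$ is nonempty.
Let $W$ be the scheme-theoretic intersection of $S$ and $S'$, let $B\subseteq W$ be the reduced union of the curves of $\cC$, and let $\widetilde B$ be the normalisation of $B$.
As $W$ is a complete intersection, $h^1(\mathcal O_W)=1+\frac12dd'(d+d'-4)$.
As $\mathcal O_W\to\mathcal O_B$ is surjective and $W$ has dimension one, $h^1(\mathcal O_B)\leq h^1(\mathcal O_W)$.
Hence $-\chi(\mathcal O_B)\leq\frac12dd'(d+d'-4)$.
On the other hand, $\chi(\mathcal O_{\widetilde B})\leq|\cC|\leq dd'$.
The length of $\mathcal O_{\widetilde B}/\mathcal O_B$ at a point $a\in B$ is at least $r(a)-1$, and so
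$$I(\cC)\leq\chi(\mathcal O_{\widetilde B})-\chi(\mathcal O_B)\leq\tfrac12dd'(d+d'-2).\qedhere$$
\end{proof}

\begin{fact}
\label{doubly}
A doubly $1$-ruled surface $S\subseteq\bP^3$ is a plane or a smooth quadric.
\end{fact}

\begin{proof}
Let $\mathcal F$ be the variety of lines in $S$.
If $\dim\mathcal F\geq2$ then a general point of $S$ lies on infinitely many of these lines.
So $S$ is a cone over each of its general points, and is a plane.
Assume therefore that $\dim\mathcal F\leq1$.

The set of points on two lines of $S$ is constructible and dense, so it contains a nonempty open set $U$.
Infinitely many lines of $S$ meet $U$.
If $\ell$ is one of them, then some one-dimensional component $\Gamma$ of $\mathcal F$ has infinitely many members meeting $\ell$ at pairwise distinct points.
It follows that every member of $\Gamma$ meets $\ell$, and that no point of $\ell$ is on infinitely many members of $\Gamma$.
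As $\mathcal F$ has finitely many components, the same $\Gamma$ serves for three distinct lines $\ell_1,\ell_2,\ell_3$.
Note that the members of $\Gamma$ cover $S$.

If two of the $\ell_i$ meet, then all but finitely many members of $\Gamma$ meet these two at distinct points, and so lie in the plane that they span.
In that case $S$ is this plane.
Otherwise the $\ell_i$ are pairwise disjoint.
Some quadric contains all three, and it meets every member of $\Gamma$ in at least three points, so it contains $S$.
An irreducible surface of degree at most two that contains disjoint lines is a smooth quadric.
\end{proof}

\bigskip

\begin{thebibliography}{99}

\bibitem{abc}
B.~Adamczewski, A.~Bostan, and X.~Caruso.
A sharper multivariate Christol's theorem with applications to diagonals and Hadamard products.
arXiv:2306.02640.

\bibitem{bm}
M.~Bays and J.-F.~Martin.
Incidence bounds in positive characteristic via valuations and distality.
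{\em Ann. H. Lebesgue} 6 (2023), 627--641.

\bibitem{bgm}
J.~Bell, D.~Ghioca, and R.~Moosa.
Effective isotrivial Mordell-Lang in positive characteristic.
arXiv preprint, 2020.

\bibitem{bj}
T.~F.~Bloom and T.~G.~F.~Jones.
A sum-product theorem in function fields.
{\em Int. Math. Res. Not.} (2014), no.~19, 5249--5263.

\bibitem{bccd}
A.~Bostan, X.~Caruso, G.~Christol, and P.~Dumas.
Fast coefficient computation for algebraic power series in positive characteristic.
In {\em Proceedings of the Thirteenth Algorithmic Number Theory Symposium}, Open Book Ser.~2 (2019), 119--135.

\bibitem{derksen}
H.~Derksen.
A Skolem-Mahler-Lech theorem in positive characteristic and finite automata.
{\em Invent. Math.} 168 (2007), 175--224.

\bibitem{dezeeuw}
F.~de Zeeuw.
A short proof of Rudnev's point-plane incidence bound.
arXiv:1612.02719.

\bibitem{eh}
J.~S.~Ellenberg and M.~Hablicsek.
An incidence conjecture of Bourgain over fields of positive characteristic.
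{\em Forum Math. Sigma} 4 (2016), e23.

\bibitem{gv}
A.~Garcia and J.~F.~Voloch.
Wronskians and linear independence in fields of prime characteristic.
{\em Manuscripta Math.} 59 (1987), 457--469.

\bibitem{gk-joints}
L.~Guth and N.~H.~Katz.
Algebraic methods in discrete analogs of the Kakeya problem.
{\em Adv. Math.} 225 (2010), 2828--2839.

\bibitem{gk}
L.~Guth and N.~H.~Katz.
On the Erd\H os distinct distances problem in the plane.
{\em Ann. of Math.} 181 (2015), 155--190.

\bibitem{gz}
L.~Guth and J.~Zahl.
Algebraic curves, rich points, and doubly-ruled surfaces.
{\em Amer. J. Math.} 140 (2018), 1187--1229.

\bibitem{kollar}
J.~Koll\'ar.
Szemer\'edi-Trotter-type theorems in dimension 3.
{\em Adv. Math.} 271 (2015), 30--61.

\bibitem{lewko}
M.~Lewko.
A Szemer\'edi-Trotter theorem in arbitrary fields.
arXiv:2609.27023.

\bibitem{pstx}
T.~Pham, C.-Y.~Shen, D.~T.~Tran, and B.~Xue.
Distance conjectures via incidence theorems.
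arXiv:2610.01795.

\bibitem{poonen}
B.~Poonen.
Zeros of sparse polynomials over local fields of characteristic $p$.
{\em Math. Res. Lett.} 5 (1998), 273--279.

\bibitem{rudnev}
M.~Rudnev.
On the number of incidences between points and planes in three dimensions.
{\em Combinatorica} 38 (2018), 219--254.

\bibitem{sv}
K.-O.~St\"ohr and J.~F.~Voloch.
Weierstrass points and curves over finite fields.
{\em Proc. London Math. Soc.} 52 (1986), 1--19.

\bibitem{tartarotti}
M.~Tartarotti.
Relative distality and incidence bounds in positive characteristic.
arXiv:2610.37532.

\end{thebibliography}

\end{document}
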